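\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\dep}{\operatorname{dep}}

\begin{document}
\title[Box-crossing without positive association]{Box-crossing for planar percolation models without positive association}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Russo--Seymour--Welsh theorem for symmetric random colourings of the triangular lattice that have finite energy and mix at a stretched exponential rate. No form of the FKG inequality is assumed, and the model need not be close to a product measure. If the two colours play the same role, the box-crossing property holds and there is no infinite cluster. This applies to the signs of Gaussian fields with oscillating covariance, and to the antiferromagnetic Ising model that corresponds to the loop $O(1)$ model with $1<x<\sqrt3$. The proof combines estimates along tree embeddings, uniform over all conditionings, with an exploration that rarely comes close to a previously explored region.
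\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the Russo--Seymour--Welsh (RSW) theory of planar percolation models that are \emph{not positively associated}. RSW estimates \cite{Russo,SW} turn crossings of boxes in the easy direction into crossings in the hard direction and into circuits. Most of what is known about critical planar percolation rests on them, including the modern proof of Harris' theorem \cite{Harris} that there is no infinite cluster at the self-dual point. They now hold for all symmetric models satisfying the FKG inequality \cite{KST}, following \cite{Tassion}; see also \cite{Baldasso} for a recent abstract version of Harris' theorem in the associated setting.

Much less is known without the FKG inequality. Beffara and Gayet \cite{BG} proved box-crossing for \emph{perturbative} families, among them the antiferromagnetic Ising model with small coupling and certain discrete Gaussian fields with oscillating covariance. Muirhead, Rivera and Vanneuville \cite{MRV} located the phase transition of planar Gaussian fields without assuming positive correlations. Their method uses sprinkling and does not reach the critical level, where they conjecture that there is no percolation. For the antiferromagnetic Ising model on the triangular lattice, Crawford, Glazman, Harel and Peled \cite{CGHP} found macroscopic loops in an explicit range of couplings, without box-crossing estimates. Some substitute for positive association is needed, since invariance and finite energy alone allow two infinite clusters of opposite colours \cite{HM}.

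We show that finite energy and spatial mixing suffice, with no smallness condition.

\medskip

We now describe the set-up. Let $\T=\{je^{i\pi/6}+ki: j,k\in\mathbb Z\}\subseteq\mathbb C$ be the triangular lattice, and let $\|\cdot\|$ be the norm whose unit ball is the convex hull of the six unit vectors of $\T$. On $\T$ it gives the graph distance. Write $B(x,L)$ for the set of sites within distance $L$ of $x$. We consider a random colouring $\sigma\in\{+,-\}^{\T}$ with law $\P$, and write $\sigma_A$ for its restriction to $A$.

\begin{assumption}\label{ass}
There are $\kappa>0$, $c_0>0$ and $\beta\in(0,1)$ such that the following hold.
\begin{itemize}
\item[(S)] $\P$ is invariant under the isometries of the plane that preserve $\T$.
\item[(FE)] $\P[\sigma_x=s\mid\sigma_A=\tau]\ge\kappa$ for every finite $A$, $x\notin A$, $\tau\in\{+,-\}^A$ and $s\in\{+,-\}$.
\item[(M)] Let $w(A,B)=c_0\sum_{x\in A,\,y\in B}\exp(-\|x-y\|^\beta)$. If $A,B$ are finite and disjoint and $w(A,B)\le1$, then for all $\tau,\tau'$,
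\[
\frac12\le\frac{\P[\sigma_A=\tau,\ \sigma_B=\tau']}{\P[\sigma_A=\tau]\,\P[\sigma_B=\tau']}\le2 .
\]
\end{itemize}
\end{assumption}

Condition (M) is a stretched exponential version of the ratio weak mixing of \cite{Alexander}. It holds, for instance, for every finitely dependent colouring.

Let $Q\subseteq\mathbb C$ be a rectangle, of any orientation, with a marked pair of opposite sides. We write $\mathrm{Cross}^+(Q)$ for the event that the edges between plus sites contain a curve in $Q$ joining these sides. We write $\mathrm{Circ}^+(n)$ for the event that a plus circuit in $B(0,30n)\setminus B(0,n)$ surrounds the origin. Our main result is a dichotomy.

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, exactly one of the following holds.
\begin{itemize}
\item[(a)] There are $c,C>0$ such that, for all $n\geq1$, the probability of a plus path from $0$ to $B(0,n)^c$ is at most $C\exp(-n^c)$.
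\item[(b)] For every rectangle $Q$,
\[
\liminf_{n\to\infty}\P[\mathrm{Cross}^+(nQ)]>0\qquad\text{and}\qquad\liminf_{n\to\infty}\P[\mathrm{Circ}^+(n)]>0 .
\]
\end{itemize}
\end{theorem}

We say that $\P$ is \emph{critical} if there is $\alpha>0$ such that, for both colours, for every rectangle $Q$ and for all large $n$,
\begin{equation}\label{eq:critical}
c(Q)\le\P[\mathrm{Cross}^\pm(nQ)]\le1-c(Q),\qquad \P[0\overset{\pm}{\lr}B(0,n)^c]\le n^{-\alpha},
\end{equation}
where $c(Q)>0$. A critical colouring has almost surely no infinite cluster.

\begin{corollary}\label{cor:main}
Under Assumption~\ref{ass}, either $\P$ is critical, or one colour satisfies {\rm(a)} and the other almost surely has an infinite cluster. If $\sigma$ and $-\sigma$ have the same law, then $\P$ is critical.
\end{corollary}

For random-cluster models satisfying the FKG inequality, a classification of this kind is given in \cite{DT}. To our knowledge, Theorem~\ref{thm:main} is the first RSW theorem for a general class of models that requires neither positive association nor a small parameter. We give two applications.

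\begin{theorem}\label{thm:gauss}
Let $f$ be a centred stationary Gaussian field on $\T$ whose law satisfies {\rm(S)}. Suppose that its covariance satisfies $|K(x)|\le C\exp(-\|x\|^\beta)$ for some $\beta\in(0,1)$, and that its spectral density does not vanish. Then the law of $\operatorname{sign}f$ is critical.
\end{theorem}

The signs and the sizes of the correlations are unrestricted. An example is the damped plane wave $K(x)=J_0(\lambda|x|)e^{-\varepsilon|x|^2}$, for any $\lambda,\varepsilon>0$. Theorem~\ref{thm:gauss} proves the lattice analogue of the conjecture of \cite{MRV} for such short-range fields.

\begin{theorem}\label{thm:ising}
Consider the Ising model on $\T$ with weights $\exp(J\sum_{x\sim y}\sigma_x\sigma_y)$. For $-\frac14\log3<J<0$, its unique Gibbs measure is critical.
\end{theorem}

The domain walls form the loop $O(1)$ model with edge weight $x=e^{-2J}\in(1,\sqrt3)$. Thus box-crossing, known from \cite{BG} for $x$ close to $1$, holds in the whole interior of the range treated in \cite{CGHP}.

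\medskip

We now comment on the proof. To glue two paths, one explores an extremal crossing $\gamma$ and tries to attach a second path to it. The explored set $S$ is highly irregular. Without the FKG inequality, the conditioning on $S$ may repel the second path along the entire length of $\gamma$.

Our first ingredient resembles the way in which Chiarini, Liu and Nitzschner \cite{CLN} handle the irregularities of a percolation cluster. They prove estimates that are uniform over the dyadic tree embeddings of \cite{Rath,Sznitman}, by a recursion across scales $L_n=L_0\ell_0^n$. A tree of depth $n$ has only $2^n$ leaves. For large $\ell_0$, any fixed cost per leaf is therefore negligible against errors of size $\exp(-L_n^\beta)$. We use a similar recursion for \emph{lower} bounds, with the explored set in the role of the environment; no theorem of \cite{CLN} is used. We connect two sites at distance $k$ while using (FE) only along a sparse tree. This costs $\exp(-Ck^{\beta/2})$, \emph{uniformly over all conditionings}. Hierarchical bridges also appear in \cite{DGRS}, and gluing by finite energy is familiar from percolation in slabs \cite{NTW}.

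The second ingredient is an exploration of the second path that always examines the available site closest to $S$. Each time it comes within distance $k$ of $S$ at a new place, the uniform estimate gives it a chance never to return to that distance. Hence it reveals on average at most $\exp(Ck^{\beta/2})$ sites at distance $k$, however large $S$ is. Each of these sites feels the conditioning with strength about $\exp(-k^\beta)$, so the total effect is bounded. The resulting Proposition~\ref{prop:transfer} replaces the FKG inequality in a variant of the reflection arguments of Smirnov (see \cite{Werner}) and of Bollob\'as and Riordan \cite{BR}.

\medskip

The article is organized as follows. Section~\ref{sec:notation} collects notation. Section~\ref{sec:tree} contains the estimates along tree embeddings, and Section~\ref{sec:transfer} the exploration argument. We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main} in Section~\ref{sec:rsw}, and the two applications in Section~\ref{sec:examples}.

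Positive constants $c,C$ may change from line to line. They may depend on $\P$ and, in Section~\ref{sec:rsw}, on the fixed shapes under consideration. They never depend on the scale or on a conditioning.

\section{Notation and useful results}\label{sec:notation}

The Euclidean norm satisfies $|x|\le\|x\|\le\frac2{\sqrt3}|x|$. We write $d(\cdot,\cdot)$ for the $\|\cdot\|$-distance between sites or sets. There are $6k$ sites at distance $k$ from a given one, so for $u\notin B$,
\begin{equation}\label{eq:tail}
w(\{u\},B)\le C\exp\big(-\tfrac12d(u,B)^\beta\big).
\end{equation}

\emph{Column $j$} consists of the sites with real part $j\sqrt3/2$. For $b\in\mathbb N$, the \emph{strip} of height $b$ is $H_b=\{x\in\T:0\le\operatorname{Im}x\le b\}$. Its bottom and top sides consist of the lowest and the highest site of each column. The strip is preserved by reflection in any column and by translation by an even number of columns. Every edge of $\T$ makes an angle of at least $\pi/6$ with the horizontal.

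Let $R[j,j']$ be the part of $H_b$ in columns $j,\dots,j'$. A \emph{block} is the image of such a set under an isometry of $\T$. It is \emph{crossed} if it contains a plus path joining (the images of) its two extreme columns.

We use standard facts of planar topology (see \cite{BR}). A rhombus of $\T$ is crossed by a plus path in one direction or by a minus path in the other. A ball that is surrounded by no minus circuit is adjacent to, or meets, an infinite plus path.

Next, split the boundary of a block $R$ into four arcs $\alpha_1,\dots,\alpha_4$, in cyclic order. If a plus path in $R$ joins $\alpha_1$ to $\alpha_3$, there is an extremal such path $\gamma$, closest to $\alpha_2$. Its \emph{explored set} $S$ consists of $\gamma$ and the sites between $\gamma$ and $\alpha_2$. The event that $\gamma$ and $S$ take given values depends only on the colours in that value of $S$. Moreover,
\begin{equation}\label{eq:shield}
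\alpha_2\subseteq S,\qquad S\cap\alpha_4\subseteq\gamma,\qquad\text{no site of $R\setminus S$ has a neighbour in $S\setminus\gamma$.}
\end{equation}

\section{Uniform estimates over tree embeddings}\label{sec:tree}

In this section we run two recursions along dyadic trees. The first is the usual upper bound, as in \cite{Rath}. The second is the lower bound on which the rest of the article relies. Let $a(L)$ be the probability of a plus path from $B(0,L)$ to $B(0,2L)^c$.

\begin{lemma}\label{lem:upper}
Either alternative {\rm(a)} of Theorem~\ref{thm:main} holds, or
\begin{equation}\label{eq:easy}
\inf_{L\in\mathbb N}a(L)>0 .
\end{equation}
\end{lemma}

\begin{proof}
A path from $B(0,100L)$ to $B(0,200L)^c$ meets the spheres of radii $120L$ and $180L$. Cover each sphere by a bounded number of balls $B(x,L)$ centred on it. The path then joins $B(x,L)$ to $B(x,2L)^c$ for one centre $x$ on each sphere. These two events depend on balls at distance at least $50L$. By (M) and \eqref{eq:tail}, there are $c_1$ and $L_*$ such that $a(100L)\le c_1a(L)^2$ for $L\ge L_*$.

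If $c_1a(L)\le e^{-1}$ for some $L\ge L_*$, then $c_1a(100^nL)\le\exp(-2^n)$ for all $n$, which gives (a). Otherwise \eqref{eq:easy} holds, since each $a(L)$ is positive by (FE).
\end{proof}

\emph{Until the end of Subsection~\ref{sub:circ} we assume \eqref{eq:easy}.} The endpoints of a path counted by $a(h)$ are at Euclidean distance at least $\frac{\sqrt3}2h$. Using the six rotations of $\T$, we obtain for every unit vector $\mathbf n$ and every $h\in\mathbb N$ that
\begin{equation}\label{eq:direction}
\P\big[\text{a plus path in $B(0,2h+1)$ has endpoints $u,v$ with }\langle v-u,\mathbf n\rangle\ge h/2\big]\ge c .
\end{equation}

For $x\in\T$, a unit vector $e\in\T$ and an integer $L\ge0$, the \emph{lens} of the segment $[x,x+Le]$ is
\[
\Lambda=\T\cap\big\{x+(s+it)e:\ 0\le s\le L,\ |t|\le\tfrac1{10}\min(s,L-s)\big\}.
\]

\begin{proposition}\label{prop:lens}
For every such lens, every finite $A$ disjoint from $\Lambda$ and every $\tau$,
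\[
\P[\text{a plus path in $\Lambda$ joins $x$ to $x+Le$}\mid\sigma_A=\tau]\ge\exp\big(-C(1+L)^{\beta/2}\big).
\]
\end{proposition}

\begin{proof}
Let $\psi(L)$ be the supremum of minus the logarithm of this probability, over all lenses of length at most $L$ and all $A,\tau$. By (FE), $\psi(L)\le(L+1)\log(1/\kappa)$. Fix an integer $\ell_0\ge100$ with $\ell_0^\beta\ge4$. Consider a lens of large length $L$, and choose coordinates in which $x=0$ and $e=1$. In these coordinates, complex conjugation preserves the lattice. Put
\[
h=\lfloor L/(1000\ell_0)\rfloor,\qquad g=\lceil(\log L)^{2/\beta}\rceil .
\]

Apply \eqref{eq:direction} with $\mathbf n=1$, and keep the part of the path between a leftmost and a rightmost site. There are at most $Ch^4$ possible pairs of endpoints. By translation invariance there is a lattice vector $v$, with $v_1=\operatorname{Re}v\in[h/2,6h]$, such that
\begin{equation}\label{eq:piece}
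\P\big[\text{a plus path in $[0,v_1]\times[-6h,6h]$ joins $0$ to $v$}\big]\ge ch^{-4}.
\end{equation}
The same holds for $\bar v$. We call a translate of either event a \emph{piece}.

Start from $s_0=\lceil L/(2\ell_0)\rceil$. Make a step $v$, a horizontal step of length $g$, a step $\bar v$, and another horizontal step of length $g$. This leads back to the real axis, at most $13h$ further to the right. Repeat until a point $s_1\ge L-L/\ell_0$ is first reached in this way. Then $s_1\le L-L/(2\ell_0)$, and we have made at most $C\ell_0$ steps.

The boxes of the pieces attached to the steps $v$ and $\bar v$ are at distance at least $g$ from each other. They lie in $\{|\operatorname{Im}|\le12h\}$, where the lens has half-width at least $50h$, so they are also at distance at least $g$ from $A$. By \eqref{eq:tail}, the weight $w$ between one box and the union of $A$ with the other boxes is at most $CL^2\exp(-\frac12\log^2L)\le1$. Hence (M) and \eqref{eq:piece} give each piece probability at least $ch^{-4}/2$, given $\sigma_A$ and the colours in the previous boxes.

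Next, colour plus the sites in the interior of the horizontal steps, using (FE). Finally, require plus paths in the lenses of $[0,s_0-1]$ and $[s_1,L]$. These two lenses lie in $\Lambda$, have length at most $L/\ell_0$, and are disjoint from each other and from all the sites used so far. Altogether we obtain a plus path from $0$ to $L$ in $\Lambda$, with conditional probability at least
\[
\exp\big(-2\psi(L/\ell_0)-C(\log L)^{2/\beta}\big).
\]

Take $L_0$ large and $L_n=L_0\ell_0^n$. We have shown that
\[
2^{-n}\psi(L_n)\le2^{-(n-1)}\psi(L_{n-1})+C2^{-n}(\log L_n)^{2/\beta},\qquad n\ge1 .
\]
The last term is summable. Thus $\psi(L_n)\le C2^n$, a constant cost for each leaf of the dyadic tree of lenses. Since $2^n\le L_n^{\beta/2}$, the claim follows.
\end{proof}

From now on, $r\ge1$ is a scale parameter, and $H$ is either $\T$ or a strip $H_b$ with $b\ge r$.

\begin{corollary}\label{cor:bridge}
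Let $x,y\in H$ with $1\le k=\|x-y\|\le r$. There is a set $\Lambda(x,y)\subseteq H$ containing $x$ such that every $u\in\Lambda(x,y)$ satisfies
\begin{equation}\label{eq:inside}
\|x-u\|+\tfrac12\|u-y\|<k,\qquad\text{and}\qquad\|u-y\|<k\ \text{ if }u\ne x .
\end{equation}
Call a plus path in $\Lambda(x,y)$ from $x$ to a neighbour of $y$ a \emph{bridge}. For every finite $A$ disjoint from $\Lambda(x,y)$ and every $\tau$,
\begin{equation}\label{eq:bridge}
\P[\text{there is a bridge}\mid\sigma_A=\tau]\ge\exp(-Ck^{\beta/2}).
\end{equation}
\end{corollary}

\begin{proof}
Write $y-x=k_1e+k_2e'$, where $e,e'$ are unit vectors of $\T$ at angle $\pi/3$, $k_1,k_2\geq0$ and $k_1+k_2=k$. There are two geodesics from $x$ to $y$ that turn at most once, and one of them stays in $H$. Indeed, both do if the vertical components of $e$ and $e'$ have the same sign. Otherwise we first move towards the midline of the strip, by a height of at most $r/2$.

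Let $(u_s)_{0\le s\le k}$ be this geodesic. Split the sites $u_0,\dots,u_{k-1}$ into at most two straight segments, the first of which ends at the turn if there is one. Let $\Lambda(x,y)$ be the union of their lenses. The two lenses are disjoint, so \eqref{eq:bridge} follows from Proposition~\ref{prop:lens}. Each lens lies between the heights of its endpoints, hence in $H$.

Every $u\in\Lambda(x,y)$ satisfies $\|u-u_s\|\le\frac18\min(s,k-s)$ for some real $s\in[0,k-1]$. Therefore
\[
\|x-u\|+\tfrac12\|u-y\|\le s+\tfrac{11}{16}(k-s)<k,\qquad\|u-y\|\le k-\tfrac78s .
\]
As $s=0$ forces $u=x$, this proves \eqref{eq:inside}.
\end{proof}

\section{Connections to an explored set}\label{sec:transfer}

In this section we show that a connection to a set stays likely under any conditioning on that set. For $I,D,T\subseteq H$, we write $\{I\lr T\text{ in }D\}$ for the event that a plus path in $D\setminus T$ joins $I$ to a neighbour of $T$. We also put $D^+=\{u\in H:d(u,D)\le4r\}$.

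\begin{proposition}\label{prop:transfer}
For every $p>0$ there are $c(p)>0$ and $r_0(p)$ such that the following holds for $r\ge r_0(p)$. Let $S\subseteq T\subseteq H$ be finite, and let $\tau\in\{+,-\}^S$.
\begin{itemize}
\item[(i)] Let $D_1,D_2,M\subseteq H$ have at most $r^3$ sites each, with $d(M,T)>r$. Let $I_j\subseteq D_j$ be functions of $\sigma_M$. If $\P[I_j\lr T\text{ in }D_j\text{ for }j=1,2]\ge p$, then
\[
\P[I_j\lr T\text{ in }D_j^+\text{ for }j=1,2\mid\sigma_S=\tau]\ge c(p).
\]
\item[(ii)] Let $I\subseteq D\subseteq H$ be deterministic with $|D|\le r^3$, and suppose that $I$, $D$ and $T$ are invariant under reflection in column $0$. If $\P[I\lr T\text{ in }D]\ge p$, then, given $\sigma_S=\tau$, with probability at least $c(p)$ a plus path in $D^+\setminus T$ joins $I$ to a neighbour $u$ of $T$ with $\operatorname{Re}u\le0$.
\end{itemize}
\end{proposition}

We may take $M=\varnothing$ and $(I_1,D_1)=(I_2,D_2)$ in (i), which gives the statement for a single connection. The constants do not depend on the size or the shape of $T$.

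\subsection{The exploration}

Fix $T$ and $M$, and one pair $(I,D)$ as in the proposition. For $y\in T$ let $\rho(y)=r-\frac14d(y,D)$. This function is $\frac14$-Lipschitz. For $u\in H\setminus T$ define the \emph{depth}
\[
\dep(u)=\min\{\|u-y\|:\ y\in T,\ \|u-y\|\le\rho(y)\},\qquad\min\varnothing=\infty,
\]
and let $\Omega$ be the set of sites of finite depth. The role of $\rho$ is to enlarge $D$ near $T$ just enough to make room for bridges. We record that
\begin{gather}
\Omega\subseteq D^+,\qquad\Omega\cap M=\varnothing,\qquad\{u\in D\setminus T:d(u,T)\le r/2\}\subseteq\Omega,\label{eq:Omega}\\
d(u,T)\le\dep(u)\le2d(u,T)\qquad\text{for }u\in\Omega.\label{eq:depth}
\end{gather}
Indeed, let $y$ realise $k=\dep(u)<\infty$. Then $k\le r$, and $d(u,D)\le\rho(y)+d(y,D)\le4r$ because $\rho(y)>0$. This gives the first two claims. For the third, a point of $T$ nearest to $u$ has $\rho\ge7r/8$. For \eqref{eq:depth}, a point $z\in T$ with $\|u-z\|<k/2$ would have $\rho(z)\ge k-\frac38k>\|u-z\|$, contradicting the definition of $k$.

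Fix a total order on $\T$. We reveal sites of $(D\cup\Omega)\setminus T$ one at a time. An unrevealed site of this set is \emph{active} if it belongs to $I$ or has a revealed plus neighbour. At each step we reveal an active site of \emph{smallest depth}, breaking ties by the order. The exploration \emph{succeeds}, and stops, when it reveals a plus neighbour of $T$. It also stops if no site is active. Clearly
\begin{equation}\label{eq:sandwich}
\{I\lr T\text{ in }D\}\subseteq\{\text{success}\}\subseteq\{I\lr T\text{ in }D^+\}.
\end{equation}

\begin{lemma}\label{lem:count}
For $1\le k\le r/2$, the expected number under $\P$ of revealed sites at distance $k$ from $T$ is at most $\exp(Ck^{\beta/2})$.
\end{lemma}

\begin{proof}
By \eqref{eq:Omega} and \eqref{eq:depth}, it suffices to bound by $\exp(Cm^{\beta/2})$ the expected number of revealed sites of depth $m$, for each integer $1\le m\le r$. For $z\in T$, define a $\frac12$-Lipschitz function on $T$ and a \emph{zone} by
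\begin{gather*}
\rho_z(y)=\min\big(\rho(y),\,m-\tfrac12\|y-z\|\big),\\
Z_z=\{u\in H\setminus T:\ \|u-y\|\le\rho_z(y)\text{ for some }y\in T\}.
\end{gather*}
Then $Z_z\subseteq\Omega\cap B(z,2m)$. A site of depth $m$ lies in $Z_z$ for any $z$ that realises its depth.

Given $x\in Z_z$, choose $y=y(x,z)\in T$ minimising $\|x-y\|-\rho_z(y)$. In particular $\|x-y\|\le\rho_z(y)\le m$. We claim that
\begin{equation}\label{eq:zone}
\Lambda(x,y)\subseteq Z_z,\qquad\text{and every site of $\Lambda(x,y)\setminus\{x\}$ has depth less than $m$.}
\end{equation}
If $u\in\Lambda(x,y)$ belonged to $T$, then \eqref{eq:inside} would give
\[
\|x-u\|-\rho_z(u)\le\|x-u\|+\tfrac12\|u-y\|-\rho_z(y)<\|x-y\|-\rho_z(y),
\]
contrary to the choice of $y$. So $\Lambda(x,y)$ avoids $T$, and \eqref{eq:zone} follows from the second inequality in \eqref{eq:inside}.

Suppose that $x$ is the first site of $Z_z$ to be revealed. Call the zone \emph{good} if there is a bridge in $\Lambda(x,y(x,z))$. In that case, \emph{no site of depth $m$ is revealed after $x$}. Indeed, until the exploration stops, the first unrevealed site of the bridge is active and has depth less than $m$.

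Split $T$ into $(4m+1)^2$ classes modulo $(4m+1)\T$. The zones centred in one class are disjoint. Let $Z^1,Z^2,\dots$ be those among them that the exploration enters, in order of first entry. Condition on $\sigma_M$, on the exploration up to the moment just before it enters $Z^i$, and on all the colours in $Z^1\cup\dots\cup Z^{i-1}$. This amounts to conditioning on an event $\{\sigma_A=\xi\}$ with $A$ finite and disjoint from $Z^i$. It determines $Z^i$, the entry site, and which of the earlier zones are good. By \eqref{eq:zone} and \eqref{eq:bridge}, the zone $Z^i$ is good with conditional probability at least $q=\exp(-Cm^{\beta/2})$.

The expected number of zones of the class that are entered up to and including the first good one is therefore at most $1/q$. No other zone of the class contains a revealed site of depth $m$. Each zone has at most $Cm^2$ sites. Summing over the classes gives the bound $Cm^4/q$.
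\end{proof}

\subsection{Proof of Proposition~\ref{prop:transfer}}

We first prove (i). Reveal $\sigma_M$ and run the explorations for $(I_1,D_1)$ and $(I_2,D_2)$. The \emph{outcome} is the pair $(A,\xi)$, where $A$ is the union of $M$ and all revealed sites, and $\xi$ is the colouring of $A$. The set $A$ is disjoint from $T$. The event that a given outcome occurs is exactly $\{\sigma_A=\xi\}$, and the outcome determines whether the explorations succeed.

For $k_0\le r/2$, let $A'$ be the set of sites of $A$ at distance more than $k_0$ from $T$. We have $|A|\le Cr^5$, so Lemma~\ref{lem:count} and \eqref{eq:tail} give
\[
\E[w(A',T)]\le C\sum_{k>k_0}\exp\big(Ck^{\beta/2}-\tfrac12k^\beta\big)+Cr^5\exp\big(-\tfrac12(r/2)^\beta\big).
\]
Choose $k_0$ and then $r_0\geq 2k_0$, depending on $p$, so that this is at most $p/4$. By Lemma~\ref{lem:count} again, there is $N=N(p)$ with $\P[|A\setminus A'|>N]\le p/4$.

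By \eqref{eq:sandwich} and Markov's inequality, with probability at least $p/2$ both explorations succeed, $w(A',T)\le1$ and $|A\setminus A'|\le N$. For each such outcome, (FE) and (M) yield
\[
\P[\sigma_A=\xi\mid\sigma_S=\tau]\ge\kappa^N\,\P[\sigma_{A'}=\xi_{A'}\mid\sigma_S=\tau]\ge\tfrac12\kappa^N\,\P[\sigma_A=\xi].
\]
Summing over these outcomes and using \eqref{eq:sandwich} proves (i), with $c(p)=\kappa^Np/4$.

For (ii), consider a tie-breaking order and its mirror image. By (S), the two resulting explorations are mirror images of each other in law. One of them therefore succeeds at a site $u$ with $\operatorname{Re}u\le0$ with probability at least $p/2$. This event is determined by the outcome, so the same argument applies. \qed

\section{Existence of long crossings and circuits}\label{sec:rsw}

In this section we deduce alternative (b) from \eqref{eq:easy}. In each application of Proposition~\ref{prop:transfer}, we fix a realisation of an explored set $S$ and of its colours. We check the hypothesis for the \emph{unconditioned} law $\P$, treating $S$ as a deterministic set, and then sum over the realisations.

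\subsection{Crossings of blocks}

\begin{proposition}\label{prop:long}
For every $\lambda>0$ there is $c>0$ such that, for all large $b$, every block of height $b$ with at most $\lambda b$ columns is crossed with probability at least $c$.
\end{proposition}

\begin{proof}
We take $H=H_b$ and $r=b$. Apply \eqref{eq:direction} with $\mathbf n=1$ and $h=\lfloor b/10\rfloor$, in a ball centred near the midline of the strip. A union bound over a bounded number of translates shows that $R[-20m,0]$ is crossed with probability at least $c$, for some integer $m\ge cb$.

It now suffices to prove the following. If $cb\le m\le Cb$ and $R[-20m,0]$ is crossed with probability at least $c$, then $R[-34m,0]$ is crossed with probability at least $c'>0$. A bounded number of iterations then gives the proposition.

Let $I$ be the part of the bottom side in columns $-m,\dots,m$. Apply \eqref{eq:direction} with $\mathbf n=i$ and $h=4b$. The resulting path crosses one of boundedly many vertical translates of $H$, and the crossing starts in one of boundedly many translates of $I$. Hence
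\begin{equation}\label{eq:arm}
\P[\text{a plus path in $H$ joins $I$ to the top side}]\ge c .
\end{equation}

\emph{Step 1.} Let $Y$ be the event that a plus path in $H$ joins $I$ to column $-19m$. We show that $\P[Y]\ge c$.

Condition on the highest crossing $\gamma$ of $R[-20m,0]$ and on its explored set $S$. Let $T$ be the union of $S$, its reflection in column $0$, and the columns $\pm20m$ of $H$. If $I$ meets $T$, then by symmetry it meets $S$. By \eqref{eq:shield} it then meets $\gamma$, and $Y$ holds.

Otherwise, put $D=R[-20m,20m]$. The set $T$ contains the top and both vertical sides of $D$, so \eqref{eq:arm} gives $\P[I\lr T\text{ in }D]\ge c$. By Proposition~\ref{prop:transfer}(ii), with conditional probability at least $c$ a plus path in $H\setminus T$ joins $I$ to a neighbour $u$ of $T$ with $\operatorname{Re}u\le0$. This path cannot cross column $-20m$, so $u\in R[-20m,0]\setminus S$. By the symmetry of $T$, the site $u$ has a neighbour in $S$ or in column $-20m$. In the first case that neighbour lies on $\gamma$, by \eqref{eq:shield}. In both cases $Y$ holds.

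\emph{Step 2.} We show that $R[-18m,16m]$ is crossed with probability at least $c$. On $Y$, either this block is crossed, or a plus path in $R[-19m,16m]$ joins the left side to the part of the bottom side in columns at least $-m$. We may assume that the second event has probability at least $\P[Y]/2$.

Condition on the extremal such path $\gamma$, closest to the remaining part of the bottom side, and on its explored set $S$. Let $T$ be the union of $S$ and column $-19m$ of $H$. Let $I'$ be column $17m$ of $H$, and put $D=R[-19m,17m]$.

Reflecting $Y$ in column $-m$ gives the event that a plus path in $H$ joins $I'$ to the bottom side in columns $-3m,\dots,-m$. These bottom sites belong to $S$. Hence $\P[I'\lr T\text{ in }D]\ge\P[Y]$. By Proposition~\ref{prop:transfer}(i), with conditional probability at least $c$ a plus path in $H\setminus T$ joins $I'$ to a neighbour of $T$. By \eqref{eq:shield}, its last site is adjacent to $\gamma$ or to column $-19m$. In both cases $R[-18m,16m]$ is crossed.
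\end{proof}

\subsection{General rectangles and circuits}\label{sub:circ}

Here $H=\T$. We use the following consequence of \eqref{eq:shield}. Let $\gamma$ be the highest crossing of a horizontal block $R$, with explored set $S$. Suppose that a path avoids $S$, starts below $R$, and is confined to a corridor that passes once across $R$, away from its vertical sides. The path cannot get above $R$ without meeting $\gamma$. So if it ends at a neighbour of $S$, it ends at a neighbour of $\gamma$.

\begin{proposition}\label{prop:rect}
For every rectangle $Q$, $\liminf_n\P[\mathrm{Cross}^+(nQ)]>0$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be a simple polygonal line from $p$ to $p'$ whose segments have directions in $\frac\pi3\mathbb Z$, with consecutive segments not parallel. We claim that for every $\delta>0$ and all large $n$, with probability at least $c$, a plus path in the $\delta n$-neighbourhood of $n\Gamma$ joins $B(np,\delta n)$ to $B(np',\delta n)$. The proposition follows by choosing a zigzag $\Gamma$ that passes through $Q$, starting and ending beyond the two marked sides.

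We use induction on the number of segments. For one segment, the claim is Proposition~\ref{prop:long}. In general, let $[q,p']$ be the last segment. By symmetry we may assume that it is horizontal and that the preceding segment arrives at $q$ from below. Choose $\delta''\ll\delta'\ll\delta$, small also in terms of $\Gamma$.

Let $\Gamma'$ be the part of $\Gamma$ up to $q$, prolonged by a length $\delta'$. Let $R$ be a horizontal block of height $\lfloor\delta''n\rfloor$ around $n[q,p']$, prolonged by $\delta'n$ beyond $nq$. Put $r=\delta''n$. Let $D$ be the $r$-neighbourhood of $n\Gamma'$, and let $I=B(np,r)$. Then $D^+$ is a corridor that passes once across $R$, away from its vertical sides.

The block $R$ is crossed with probability at least $c$. Condition on its highest crossing $\gamma$, and take $T=S$. Every path in $D$ from $I$ to the far end of $D$ meets $\gamma$. So $\P[I\lr T\text{ in }D]\ge c$ by the induction hypothesis. By Proposition~\ref{prop:transfer}(i), with conditional probability at least $c$ a plus path in $D^+$ joins $I$ to a neighbour of $\gamma$. Continuing along $\gamma$ proves the claim.
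\end{proof}

\begin{proposition}\label{prop:circ}
$\liminf_n\P[\mathrm{Circ}^+(n)]>0$.
\end{proposition}

\begin{proof}
Let $R_\pm$ be blocks within bounded distance of the rectangles $[-20n,20n]\times\pm[4n,5n]$. Let $D_1=e^{i\pi/3}R_+$ and $D_2=e^{i\pi/3}R_-$, and put $r=n/100$. The $10r$-neighbourhood of each $D_j$ is a corridor that passes once across each of $R_\pm$, away from their vertical sides. By Proposition~\ref{prop:long} and (M), with probability at least $c$ both $D_1$ and $D_2$ are crossed.

First condition on the lowest crossing $\gamma_-$ of $R_-$, and let $T$ be its explored set. Apply Proposition~\ref{prop:transfer}(i) with $M=\varnothing$ and with $I_j$ the upper end of $D_j$. Writing $D_j'$ for the $5r$-neighbourhood of $D_j$, we obtain
\begin{equation}\label{eq:U}
\P\left[\begin{array}{c}\text{$\gamma_-$ exists and, for $j=1,2$, a plus path in $D_j'$}\\ \text{joins $\gamma_-$ to the upper end of $D_j$}\end{array}\right]\ge c .
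\end{equation}

Now start afresh, and condition only on the highest crossing $\gamma_+$ of $R_+$. Let $T$ be its explored set and let $M=R_-$. Put $I_j=\gamma_-\cap D_j'$, with $I_j=\varnothing$ if $R_-$ is not crossed. These sets are functions of $\sigma_M$, and $d(M,T)>r$. The paths in \eqref{eq:U} must meet $T$. Hence Proposition~\ref{prop:transfer}(i) applies to the pairs $(I_j,D_j')$. It shows that, with conditional probability at least $c$, plus paths in both corridors join $\gamma_-$ to $\gamma_+$.

These two paths, together with parts of $\gamma_-$ and $\gamma_+$, form a closed plus walk in $B(0,30n)\setminus B(0,n)$. Its four parts lie in convex neighbourhoods of the four sides of a parallelogram around the origin, and these neighbourhoods avoid the origin. So the walk winds around the origin, and it contains the required circuit.
\end{proof}

\subsection{Proof of the main results}

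\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:upper} and Propositions~\ref{prop:rect} and~\ref{prop:circ}, one of (a) and (b) holds. Under (a), a union bound gives $\P[\mathrm{Circ}^+(n)]\le Cn^2\exp(-n^c)$ for some $c>0$, so they exclude each other.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Theorem~\ref{thm:main} applies to each colour. Suppose that one colour, say minus, satisfies (a). A minus circuit around $B(0,n)$ passes through a site $ki$ with $k>n$ and has diameter at least $k$. The probability that such a circuit exists therefore tends to $0$. So there is almost surely an infinite plus cluster.

Suppose instead that both colours satisfy (b). A crossing of $nQ$ by one colour excludes a transversal crossing by the other, which gives the first part of \eqref{eq:critical}. The events $\mathrm{Circ}^\mp(100^k)$, $k\geq1$, depend on annuli at distance at least $\frac12100^k$ from the preceding ones. By (M), for large $k$ each has probability at least $c$ given the preceding annuli. This gives the second part of \eqref{eq:critical}.

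Finally, the two colours cannot both satisfy (a), since one of them crosses each rhombus. If $\sigma$ and $-\sigma$ have the same law, both therefore satisfy (b).
\end{proof}

\section{Gaussian fields and the antiferromagnetic Ising model}\label{sec:examples}

In both models $\sigma$ and $-\sigma$ have the same law, so it remains to check Assumption~\ref{ass}.

\begin{proof}[Proof of Theorem~\ref{thm:gauss}]
The spectral density is continuous, so it has a minimum $\lambda>0$. Let $V\subseteq\T$ be finite. Let $\Sigma$ be any symmetric matrix indexed by $V$ with
\begin{equation}\label{eq:class}
\Sigma\ge\lambda\,\mathrm{Id},\qquad|\Sigma(x,y)|\le|K(x-y)| .
\end{equation}
The covariance matrix of $f$ on $V$ is an example. Let $X$ be a centred Gaussian vector with covariance $\Sigma$, let $G=\Sigma^{-1}X$, and let $O$ be an open orthant. We first show that
\begin{equation}\label{eq:moment}
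\E[G_x^2\mid X\in O]\le C,\qquad\E[X_x^2\mid X\in O]\le C,
\end{equation}
uniformly in $V$, $\Sigma$, $O$ and $x$.

Integration by parts in the coordinate $y$ has no boundary term at $X_y=0$ and gives $\E[X_yG_y\mid X\in O]=1$. Let $\Phi$ be the diagonal matrix with entries $\phi_y=(1+\varepsilon\|y-x\|)^{-2}$. By the Schur test,
\[
\|\Phi\Sigma\Phi^{-1}-\Sigma\|_{\ell^2\to\ell^2}\le\sum_{u\in\T}|K(u)|\big((1+\varepsilon\|u\|)^2-1\big)\le\lambda/2,
\]
for $\varepsilon>0$ depending only on $K$. Consequently
\[
C\ge\sum_y\phi_y^2=\E\big[\langle\Phi\Sigma\Phi^{-1}\Phi G,\Phi G\rangle\mid X\in O\big]\ge\tfrac\lambda2\,\E[G_x^2\mid X\in O].
\]
This is the first bound in \eqref{eq:moment}. The second follows from $X=\Sigma G$ and the summability of $K$.

Given the other coordinates, $X_x$ is Gaussian with variance $s^2=1/\Sigma^{-1}(x,x)\in[\lambda,K(0)]$ and mean $\mu=X_x-s^2G_x$. By \eqref{eq:moment}, the second moment of $\mu$ given the signs of the other coordinates is at most $C$. With conditional probability at least $\frac12$ we thus have $\mu^2\le2C$, and then each sign of $X_x$ has probability at least $c$. This proves (FE).

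For (M), take $V=A\cup B$. Let $\Sigma_t$, $0\le t\le1$, be the covariance matrix of $f$ on $V$ with the entries between $A$ and $B$ multiplied by $t$. It is a convex combination of $\Sigma_0$ and $\Sigma_1$, so it satisfies \eqref{eq:class}. Its Gaussian density $\varphi_t$ solves
\[
\partial_t\varphi_t=\sum_{x\in A,\,y\in B}K(x-y)\,\partial_x\partial_y\varphi_t=\sum_{x\in A,\,y\in B}K(x-y)\big(G_xG_y-\Sigma_t^{-1}(x,y)\big)\varphi_t .
\]
Let $p_t=\int_O\varphi_t$. By \eqref{eq:moment} and $|\Sigma_t^{-1}(x,y)|\le1/\lambda$,
\[
|\log(p_1/p_0)|\le C\sum_{x\in A,\,y\in B}|K(x-y)| .
\]
The quotient $p_1/p_0$ is the ratio in (M). So (M) holds if $c_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
Condition (FE) is clear. The model is called \emph{weakly mixing} if there are $c,C>0$ with the following property. For all finite $\Delta\subseteq V$, the laws on $\Delta$ of the model in $V$ under any two boundary conditions differ in total variation by at most $C\sum_{x\in\Delta,\,y\notin V}e^{-c\|x-y\|}$. Weak mixing implies that the Gibbs measure is unique, hence that it satisfies (S) and is invariant under the spin flip.

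For finite-range Gibbs measures, Alexander \cite{Alexander} proved that weak mixing implies ratio weak mixing. This means that the ratio in (M) differs from $1$ by at most $C'\sum_{x\in A,\,y\in B}e^{-c'\|x-y\|}$, whenever this quantity is less than $1$. His result applies because $\T$ is $\mathbb Z^2$ with one family of diagonals added, and it gives (M).

We recall Newman's argument \cite{Newman}, which yields weak mixing. Open each edge whose endpoints have opposite spins with probability $p=1-e^{2J}$. The open edges follow the wired random-cluster measure $\phi$ in $V$ with parameters $p$ and $q=2$, conditioned on a decreasing event. This event is that some spin configuration extending the boundary condition has opposite spins across every open edge. The open edges are therefore dominated by $\phi$, and the domination persists given ordered states on any set of edges.

Sample the edge configurations for two boundary conditions and for $\phi$ monotonically, edge by edge, while exploring the boundary cluster of $\phi$. At the end, all edges leaving this cluster are closed in all three configurations. The spins outside the cluster then have the same law under both boundary conditions. The total variation distance is thus at most the $\phi$-probability that $\Delta$ is connected to the boundary.

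The critical coupling of the ferromagnetic model on $\T$ is $\frac14\log3>|J|$, so $\phi$ is subcritical. By \cite{DRT}, the wired probability that the centre of a ball of radius $n$ is connected to its boundary is then at most $e^{-cn}$. Monotonicity in the domain and a union bound over $\Delta$ complete the proof.
\end{proof}

We close with the limits of these results.

\begin{remark}
(1) The restriction on $J$ in Theorem~\ref{thm:ising} is used only to verify weak mixing. The conclusion holds at every coupling for which the model is weakly mixing. We do not prove that this is the case for all $J<0$.

(2) The Gaussian examples of \cite{BG} are perturbative but may have polynomially decaying correlations, which (M) does not allow. Our method would cover polynomial mixing of a sufficiently high order if the lower bound in Proposition~\ref{prop:lens} could be made polynomial.

(3) The conjecture of \cite{MRV} for smooth fields in the continuum, and in particular for the random plane wave, is not settled here. Such fields have no analogue of (FE), and the random plane wave does not satisfy (M).
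\end{remark}

\end{document}
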